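# Left orders and taut foliations on non-Haken 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed, orientable, irreducible, non-Haken 3-manifold with left-orderable fundamental group has a co-oriented taut foliation, and hence is not an L-space. It follows that every closed, orientable, irreducible 3-manifold with left-orderable fundamental group contains an essential lamination.

## 1. Introduction

Throughout, $M$ is a closed, connected, orientable, irreducible 3-manifold and $G=\pi_1(M)$. Incompressible surfaces in $M$ are closed, connected, orientable, embedded and of positive genus. We call $M$ *Haken* if it contains one.

The L-space conjecture [BGW, Ju] predicts that the following are equivalent.

- **(LO)** $G$ is nontrivial and left-orderable.
- **(CTF)** $M$ has a co-oriented taut foliation.
- **(NLS)** $M$ is not a Heegaard Floer L-space.

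**Previous results.** The only implication known in general is CTF ⇒ NLS [OS, Bo, KR]. The implication LO ⇒ CTF is known in three general cases:

- when $b_1(M)>0$, by Gabai [Ga];
- for graph manifolds, by Boyer and Clay [BC] (see also [HRRW]);
- in Heegaard genus two, by Li [Li], following work of S. Rasmussen.

It has also been tested on many examples [Du]. For general $M$, a left order was known to give only a singular foliation, or a foliation of $M$ minus a ball [BHW, Zh].

**New results.**

**Theorem A.** *Suppose $G$ acts on $\mathbb R$ by orientation-preserving homeomorphisms, and neither $G$ nor the fundamental group of any incompressible surface in $M$ fixes a point. Then $M$ has a co-oriented taut foliation.*

A nontrivial countable left-orderable group acts on $\mathbb R$ without a global fixed point. So Theorem A gives the following, with no restriction on Heegaard genus.

**Corollary B.** *If $M$ is non-Haken, then LO ⇒ CTF and LO ⇒ NLS.*

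Incompressible surfaces and taut foliations both give essential laminations [GO]. Hence:

**Corollary C.** *Every $M$ satisfying LO contains an essential lamination.*

Point stabilisers for the action of $\widetilde{PSL}_2(\mathbb R)$ on the line are solvable. Hence:

**Corollary D.** *If $M$ is hyperbolic and $G$ embeds in $\widetilde{PSL}_2(\mathbb R)$, then $M$ satisfies CTF and NLS.*

When $b_1(M)=0$, our foliation has a transverse $(G,\mathbb R)$-structure. Thurston asked when a left order gives such a foliation [Ca2, Question 8.1]. For non-Haken manifolds it always does.

We do not prove LO ⇒ CTF for those Haken rational homology spheres that have no action as in Theorem A.

**Method.** Zannad [Za] builds laminations by splitting a branched surface. Among the over, under and neutral splittings he always chooses one that preserves an acyclicity condition, and he then passes to a limit.

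His construction suggests a link between orders and laminations. In our setting, the lifted complementary regions of a branched surface carry heights in an ordered $G$-set, and comparing two heights can be viewed as choosing an over, under or neutral splitting. (Orders also direct splittings in [Li, Zh].) We vary the heights so that the boundaries of the complementary regions minimise $\text{weight}-\kappa\chi$.

For small $\kappa$ this is easy to arrange. The main work is to show that $\kappa$ can always be increased. As $\kappa\to\infty$, the complementary regions become products.

The energy is a variant of Scharlemann's generalised Thurston norm [Sc] and is related to the $\gamma$-reduction of [MSY]. Section 5 uses the classical descent through double covers. Section 7 is modelled on Perron's method.

**Quoted results.** Besides the loop and sphere theorems and elementary normal surface theory, we use the following.

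- If $b_1(M)>0$, then $M$ satisfies CTF [Ga]. We therefore assume $b_1(M)=0$.
- If $G$ has a nontrivial left-orderable quotient, then $G$ is left-orderable [BRW].
- Covers of orientable irreducible 3-manifolds are irreducible [MSY].
- $M$ has a one-vertex triangulation [JR].
- A topological foliation of $M$ is isotopic to one with smooth leaves and continuous tangent planes [Ca1].

## 2. Regions and energy

Fix a one-vertex triangulation of $M$. Let $\beta$ denote its 1-skeleton, or any preimage of it, and let $d$ be the largest degree of an edge. Until §8, fix an integer $K\ge1$ and put $r=dK+1$.

The *weight* of a surface $F$ is $w(F)=|F\cap\beta|$. For a rational $\kappa\in(0,K]$, its *energy* is
$$E(F)=E_\kappa(F)=w(F)-\kappa\chi(F).$$
A sphere is *negative* if its weight is less than $2\kappa$.

### Regions

A *chamber* is a piece obtained by cutting a tetrahedron along disjoint normal discs, with each normal disc in its boundary labelled *top* or *bottom*. It meets the faces in *polygons*. A chamber between two parallel discs is a *prism*. A prism, or a quadrilateral between two parallel arcs, is a *product* if it has one top and one bottom side.

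A *region* $V$ is a 3-manifold immersed in $M$, obtained by gluing chambers along polygons compatibly with the labels. We require that:

- every unglued polygon is a product quadrilateral (these form the *vertical boundary*);
- $V$ is irreducible;
- the top $\partial_+V$ and the bottom $\partial_-V$ have no sphere components.

Regions may be disconnected or noncompact. The manifold $M$ is a region.

The *sites* of $V$ are the vertices of the triangulation in $V$ and the polygons that meet all three edges of their face. Every chamber other than a prism contains a site. When $V$ is cut along a normal surface, each site passes to exactly one side.

A *chain* is a sequence of chambers in which consecutive terms share a polygon. The *depth* of a chamber is the least number of terms in a chain joining it to a chamber that contains a site. A region is *shallow* if all its non-product chambers have depth at most $r$.

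The *blocks* of a shallow region are the connected pieces obtained by gluing its chambers of depth at most $3r$ along their common polygons. Blocks are regions. For irreducibility, note that the omitted chambers meet $\partial V$, so they cannot lie inside a ball.

### Cuts

A *cut* of $V$ is a properly embedded surface $\Sigma$ dividing $V$ into an *upper side* containing $\partial_+V$ and a *lower side* containing $\partial_-V$. It must meet each quadrilateral of the vertical boundary in one horizontal arc. We regard $\partial_\pm V$, pushed inwards, as cuts.

The two *sums* of transverse cuts with upper sides $X,Y$ are the cuts with upper sides $X\cap Y$ and $X\cup Y$. Together they have the same total $w$ and $\chi$ as the original pair.

To *clean* a cut, delete its spheres and all components inside the balls they bound. For compact $V$, let $m(V)$ be the least energy of a sphere-free cut. It exists because $\chi$ is bounded above on such cuts. Closed components other than spheres have nonnegative energy, so every cut satisfies
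$$E(\Sigma)-E(\text{spheres of }\Sigma)\ \ge\ m(V).\tag{1}$$

Let $\Sigma$ be sphere-free, and let $D$ be a disc with $D\cap\Sigma=\partial D$. If we surger along $D$ and clean, one of three things happens.

- **(S1)** No sphere arises. Then $\chi$ rises by 2 and $E$ changes by $2w(D)-2\kappa$.
- **(S2)** A torus becomes a sphere. Then $E$ drops by at least the weight of that torus.
- **(S3)** $\partial D$ bounds a disc $D'\subset\Sigma$, which is replaced by $D$. Then $E$ changes by at most $w(D)-w(D')$.

An *edge compression* is a disc bounded by an arc of $\beta$ and an arc in $\Sigma$, with interior missing both. Haken's normalisation uses isotopies across edge compressions, surgeries along discs of weight 0, and cleaning. It does not raise the energy of a sphere-free cut. At energy $m(V)$, it can only isotope the cut preserving $\beta$ and delete tori of weight 0.

A *minimiser* is a sphere-free cut of energy $m(V)$ with no component of weight 0. Thus minimisers can be taken normal. By (1):

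**(2)** *If a cut has energy at most $m(V)$ and no negative sphere, then its energy is $m(V)$ and all its spheres have weight exactly $2\kappa$. Deleting these spheres and any tori of weight 0 leaves a minimiser.*

**Definition.** A compact region $V$ is *taut* if $\partial_+V$ and $\partial_-V$ are minimisers. It is *stable* if moreover $\chi(\Sigma)\le\chi(\partial_+V)$ for every minimiser $\Sigma$.

Let $\gamma\subset\beta\cap V$ be a closed set missing $\partial_+V$, each of whose components meets $\partial_-V$. A taut $V$ is *stable relative to $\gamma$* if the same inequality holds for all minimisers disjoint from $\gamma$.

**Lemma 2.1.** *Let $\Sigma$ be a minimiser. Let $D$ be an embedded disc with $\partial D\subset\Sigma$ and $w(D)<\kappa$, whose interior meets $\Sigma$ transversely in finitely many circles. Then $\partial D$ bounds a disc in $\Sigma$ of weight at most $w(D)$.*

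*Proof.* If there are no circles, minimality excludes (S1) and (S2), and (S3) gives the claim.

In general, use induction on the number of circles. Each circle bounds a disc in $\Sigma$ no heavier than the disc it bounds in $D$. If one of these discs contains $\partial D$, we are done. Otherwise choose one that is innermost in $\Sigma$, substitute it for the corresponding subdisc of $D$, and push off. This removes a circle without increasing the weight. ∎

A *slab* of a normal cut $\Sigma$ is a maximal family of prisms between parallel discs of $\Sigma$, joined along quadrilaterals. Its regular neighbourhood in $V$ cut along $\Sigma$ is an $I$-bundle over a connected surface.

**Lemma 2.2.** *Let $\Sigma$ be a normal minimiser, and let $P\subset\Sigma$ be the horizontal boundary of the $I$-bundle of a slab. Some component of $P$ lies in a disc of $\Sigma$ that has weight at most $\kappa$ and is bounded by a curve of $\partial P$. Hence the slab has at most $d\kappa$ prisms and lies at depth at most $r$.*

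*Proof.* Suppose there is no such disc. Let $\Sigma'$ be the cut obtained by replacing $P$ with the vertical annuli of the $I$-bundle. These annuli have weight 0.

A negative sphere of $\Sigma'$ contains one of these annuli, $A$, and the core of $A$ bounds a disc of weight less than $\kappa$ in that sphere. By Lemma 2.1, both curves of $\partial A$ bound discs of weight less than $\kappa$ in $\Sigma$. By assumption these discs contain no component of $P$. So the sphere is their union with $A$.

Let $P'$ be the union of $P$ and all discs arising in this way. Then $\Sigma'$ without its negative spheres has energy $E(\Sigma)-E(P')$. By (1), $E(P')\le0$. Every component of $P'$ has positive weight, so one of them is a disc of weight at most $\kappa$. This is a contradiction.

Each component of $P$ covers the base of the $I$-bundle, which bounds the number of prisms. The base has boundary, so the slab abuts a piece that is not a prism. That piece contains a site. ∎

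**Lemma 2.3.**

(a) *A taut region is shallow, and a normal minimiser divides it into two taut regions.*

(b) *The normal minimisers of a compact shallow region $V$ are exactly the cuts obtained by extending normal minimisers of its blocks by a single sheet through the remaining chambers. Hence $V$ is taut, stable, or stable relative to $\gamma$ if and only if all its blocks are.*

*Proof.* (a) For shallowness, apply Lemma 2.2 to $\partial_\pm V$. The two sides of a minimiser are irreducible, because no component of the minimiser lies in a ball. They are taut, because their cuts are cuts of $V$.

(b) By Lemma 2.2, a normal minimiser has a single sheet in each chamber of depth greater than $r$. So a normal minimiser of $V$ restricts to cuts of the blocks.

Conversely, extend minimisers of the blocks, and suppose the result contains a sphere. The sphere must leave the blocks. It must also reach depth at most $r$, since otherwise it is parallel to a component of $\partial_+V$. So it contains more than $2r$ normal discs and has weight greater than $2\kappa$. Now apply (2). ∎

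If a noncompact region has finitely many non-product chambers, a *large compact part* of it is the union of all chambers within some sufficiently large chain distance of them.

## 3. Stacking regions

Stability concerns ties between minimisers, so spheres of energy exactly zero matter. The next lemma is what excludes them.

**Lemma 3.1.** *A minimiser $\Sigma$ does not contain three parallel discs of weight $\kappa$. That is, no embedded $D\times[1,3]$ meets $\Sigma$ in $D\times\{1,2,3\}$ and meets $\beta$ in exactly $\kappa$ vertical arcs.*

*Proof.* Suppose there is one, and take $\Sigma$ normal. Write $D_i=D\times\{i\}$. We show that every normal arc $a$ of $\Sigma$ starting in $D_2$ ends in $D_2$, and is homotopic in $\Sigma$, relative to its ends, into $D_2$. The component containing $D_2$ is then closed and simply connected, which is a contradiction.

Of three consecutive normal arcs leaving an edge of a triangle, the middle one is parallel to a neighbour. So we may assume that $a$ and the adjacent arc starting in $D_1$ are the horizontal sides of a rectangle $R$. Its vertical sides lie on $\beta$, and its interior misses $\Sigma\cup\beta$.

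Put $N=D\times[1,2]$ and $A=\partial D\times[1,2]$. Replacing $D_1\cup D_2$ by $A$ preserves the energy and gives another minimiser $\Sigma'$.

We now simplify $R\cap A$. The core of $A$ bounds no disc of weight 0, by Lemma 2.1. So all circles of $R\cap A$ are trivial in $A$, and we remove them.

If some arc of $R\cap A$ is inessential in $A$, surger $R$ along an outermost half-disc of $A$. The arc cannot join the two horizontal sides of $R$, since the surgery would then give an edge compression of $\Sigma$. So the surgery splits off a disc of weight 0. By Lemma 2.1, it preserves the homotopy classes of the horizontal sides. Thus we may assume that all arcs of $R\cap A$ span $A$.

No arc has both ends on one horizontal side of $R$. Indeed, an outermost bigon cannot lie in $N$. Outside $N$, it would be a disc of weight 0 whose boundary on $\Sigma'$ crosses the core of $A$ once, contrary to Lemma 2.1.

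So $A$ divides $R$ into rectangles lying alternately inside and outside $N$. The first lies inside $N$. So does the last, since otherwise it is an edge compression of $\Sigma'$.

By Lemma 2.1, the boundary of each outside rectangle bounds a disc in $\Sigma'$. This disc meets $A$ in one band. Removing the band leaves two discs, which show that each horizontal side of the rectangle is parallel into the curve $\partial D_i$ on which it starts. Hence $a$ is homotopic into $D_2$ as claimed. ∎

**Proposition 3.2.** *Let a normal cut $S$ divide a compact region $V$ into taut regions $V_1$ (upper) and $V_2$ (lower). Then $V$ is taut. If $S$ misses $\gamma$, $V_1$ is stable and $V_2$ is stable relative to $\gamma$, then $V$ is stable relative to $\gamma$. In particular, stacking preserves stability.*

*Proof.* Lemma 2.1 holds for $S$ in $V$, because its base case takes place in $V_1$ or $V_2$.

First take $\gamma=\emptyset$. Among minimisers $\Sigma$ of $V$ that miss $\gamma$, choose one with $\chi(\Sigma)$ maximal. Subject to this, let $\Sigma$ be transverse to $S$, with boundary disjoint from $\partial S$, and with the fewest intersection curves. These curves cut $S$ and $\Sigma$ into *patches*.

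**Claim 1.** *No intersection curve bounds a disc of weight at most $\kappa$ in $S$, or a disc of weight less than $\kappa$ in $\Sigma$.*

Suppose $D\subset S$ is an innermost such disc, and surger $\Sigma$ along it. The choice of $\Sigma$ excludes (S1) and (S2). In (S3), minimality gives $w(D')\le w(D)$, and Lemma 2.1 for $S$ excludes strict inequality. So we obtain a minimiser with the same $\chi$ and fewer curves, a contradiction. The assertion about $\Sigma$ now follows from Lemma 2.1 for $S$.

A sphere in a sum of $S$ and $\Sigma$ has at least two disc patches, so it is not negative. The sums are cuts of $V_1$ and $V_2$, so each has energy at least $E(S)$. Hence $E(\Sigma)\ge E(S)$. Thus $S$ is a minimiser and $V$ is taut.

Now make the same choice of $\Sigma$ for the given $\gamma$. Claim 1 still holds, and both sums have energy $m(V)$. It suffices to show that they are sphere-free. For then the hypotheses give
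$$\chi(\Sigma)+\chi(S)\le\chi(\partial_+V)+\chi(S).$$

Call a disc patch of $\Sigma$ of weight $\kappa$ *critical*. Call an annulus of weight 0 *empty*.

**Claim 2.** *The patch of $\Sigma$ adjacent to a critical disc $D$ is not an empty annulus.*

Suppose it is an empty annulus $A$. Surger $S$ along $D$ and then along $D\cup A$. The energy is unchanged, and the result has four parallel discs of weight $\kappa$. By Claim 1 it has no negative sphere. By Lemma 3.1 it has a sphere, and by (2) this sphere has weight $2\kappa$. Hence $\partial A$ bounds an empty annulus $A'\subset S$.

The exterior of $\beta$ in $V$ is a union of handlebodies. By Claim 1, Lemma 2.1 and the loop theorem, $\partial D$ is essential in it. So the torus $A\cup A'$ bounds a solid torus $U$ disjoint from $\beta$.

The disc $D$ lies outside $U$, so irreducibility of $V$ makes $\partial D$ a longitude of $U$. The interior of $U$ misses $S$, because a longitude is not null-homologous in $U$ and $S$ has no component of weight 0. Pushing $\Sigma$ across $U$ removes intersection curves, a contradiction.

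**Claim 3.** *Suppose a patch $A$ of $S$ is an empty annulus, and one of its boundary curves bounds a critical disc $D$. Then the other bounds a critical disc $D'$. Replacing $D'$ by a pushed-off copy of $A\cup D$ gives a minimiser.*

Surger $\Sigma$ along that copy. As in Claim 1, case (S3) occurs, with a disc $D'$ of weight exactly $\kappa$. If $D'$ contained further curves, an innermost disc would carry all of its weight, and the next patch would be an empty annulus. This contradicts Claim 2.

Finally, suppose one of the sums contains a sphere. By (2) its weight is $2\kappa$. So it consists of two critical discs $D_1,D_2$ and empty annuli. By Claims 2 and 3, it is $D_1\cup A\cup D_2$ for a single patch $A\subset S$.

The other patch of $S$ at $\partial D_1$ is not an empty annulus. Otherwise, applying Claim 3 on both sides of $D_1$ would give a minimiser with three parallel copies of $D_1$. (The two replaced discs are distinct, since $S$ has no torus of weight 0.) The same holds at $\partial D_2$.

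Surger the *other* sum along $D_1$ and along a pushed-off copy of $A\cup D_1$. This preserves its energy and creates four parallel discs of weight $\kappa$. No sphere of the result is negative.

The patch adjacent to each new disc is neither an empty annulus nor a disc of weight at most $\kappa$. So a sphere containing a new disc would have weight greater than $2\kappa$. By (2), the four discs therefore lie in a minimiser. This contradicts Lemma 3.1. ∎

From now on, $\mathcal P$ denotes either of the properties "taut" and "stable".

## 4. Layerings

Let $\hat\Omega\to\Omega$ be a regular cover of a compact region, with torsion-free deck group $\Gamma$. Either this is the universal cover $\tilde M\to M$, or every component of $\Omega$ has boundary. Let $\Gamma$ act on a totally ordered set $T$, preserving the order.

A *layering* divides each chamber of $\hat\Omega$, by finitely many disjoint nested normal cuts, into *layers*. These carry *heights* in $T$ that strictly decrease from top to bottom. Layers consisting only of product chambers may be freely inserted or deleted, so there is a layer of every height. We require the data to be $\Gamma$-equivariant, and to agree on common polygons up to normal isotopy.

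The layers of height $t$ fit together into a manifold $W_t$. We call $\partial_\pm W_t$ the *level surfaces*. Each site of $\hat\Omega$ lies in exactly one $W_t$, so it has a height. Collapsing the product chambers gives the branched surface described in the introduction.

A layering is *shallow* if every $W_t$ is shallow. Its *blocks* are then the blocks $V$ of the $W_t$. The stabiliser $H$ of such a block fixes $t$, and $V/H$ is compact.

A *$\mathcal P$-layering* is a shallow layering in which every $V/H$ is a region with property $\mathcal P$. A layering is *free* if $\Gamma$ acts freely on $T$. In that case each $W_t$ has finitely many non-product chambers.

**Lemma 4.1.** *In a taut layering, neither side of a level surface has a compact component in the interior of $\hat\Omega$. Hence the part of $\hat\Omega$ between two level surfaces is a region.*

*Proof.* Let $Z$ be such a component, say of an upper side. Let $s$ be the greatest height of a non-product chamber in $Z$. Then $W_s\cap Z$ has empty top and nonempty bottom. It has no product chambers, so its components are blocks. But a block with empty top and nonempty bottom is not taut.

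A sphere component of a level surface, or a reducing sphere between two level surfaces, would bound a ball containing such a $Z$. ∎

**Lemma 4.2.** *In a free shallow layering of $\tilde M$, the sum of $\chi(\partial_+V)-\chi(\partial_-V)$ over the orbits of blocks is zero. The same holds for $w$.*

*Proof.* Fix an edge, face or tetrahedron of $\tilde M$. Count the points, arcs or discs of a level surface in it. The count is zero at very high and very low levels, so its changes sum to zero. Each change is caused by non-product pieces, and each such piece lies in one block. Now add over the orbits of simplices, with signs for $\chi$. ∎

### Refinement

Let $Q$ be the finite set of chambers within chain distance $6r$ of a fundamental domain of $\hat\Omega$. The blocks of a layering are determined by its pattern of cuts and the relative order of the heights of the non-product layers in $Q$.

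Say that $L'$ *refines* $L$ if it is obtained by subdividing the layers of $L$, and its heights in $Q$ respect all strict inequalities between the heights of the non-product layers of $L$ there. Then any chain of at most $6r$ chambers that starts at a site and lies in one level of $L'$ also lies in one level of $L$. This has two consequences.

- If $L'$ is shallow, so is $L$.
- If $L$ is shallow, the blocks of $L'$ are exactly the blocks of the layerings that $L'$ induces on the blocks of $L$.

Put $I=[-1,1]$. A *real layering* for $\rho:\Gamma\to\mathrm{Homeo}_+(I)$ is a layering with heights in $I$.

A *scale over $\rho$* is a lexicographically ordered set $T=T'\times\mathbb Q$, with $\Gamma$ acting freely on $T'$, together with an equivariant monotone map $t\mapsto\bar t$ to $I$. We use two kinds.

- $T'$ is countable, and $I$ is the completion of $T$ with endpoints added.
- $T'=I\times\Gamma$, ordered lexicographically using a left order on $\Gamma$.

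In both cases the image of $T$ is dense. We call $\bar t$ the *real height*.

**Lemma 4.3 (limits).** *Let $L_n$ be taut layerings with heights in scales over $\rho_n$, where $\rho_n\to\rho$ uniformly on generators. A subsequence converges to a shallow real layering $L$ for $\rho$. For large $n$, $L_n$ refines $L$. The conclusion of Lemma 4.1 holds for $L$.*

*Proof.* Shallowness bounds the number of orbits of non-product chambers in terms of $\Omega$ and $r$. So we may assume that the patterns of cuts and their matchings are constant, and that all real heights converge. Merge the layers whose heights have the same limit.

The refinement condition involves finitely many strict inequalities, so it holds for large $n$. Every compact portion of a level surface of $L$ occurs in $L_n$ for large $n$, which gives the last assertion. ∎

A cover with deck group $H$ is *$\mathcal P$-flexible* if, for every left order on $H$, it has a $\mathcal P$-layering with heights in $H\times\mathbb Q$. We apply this term to a block $V$ through the cover $V\to V/H$. For trivial $H$, it holds whenever $V$ has property $\mathcal P$.

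**Lemma 4.4 (substitution).** *Let $L$ be a shallow real layering for $\rho$, all of whose blocks are $\mathcal P$-flexible. Fix finitely many sites and $\delta>0$. For every $\rho'$ close enough to $\rho$ and every scale $T$ over $\rho'$, there is a $\mathcal P$-layering refining $L$, with heights in $T$, in which the real heights of these sites change by less than $\delta$.*

*For any orbit of blocks of height less than $1$, we may also require that its chosen sites be strictly raised. For an orbit of height greater than $-1$, we may instead require that they be strictly lowered.*

*Proof.* Let $V$ be a block with height $t$ and stabiliser $H$. A $\mathcal P$-layering of $V$ with heights in $H\times\mathbb Q$ depends on only finitely many inequalities in $H$. The space of left orders on $H$ is compact. So a finite list of such layerings serves for all orders.

Choose $s=(s',q)\in T$ with $\bar s$ near $t$, and order $H$ by the orbit of $s'$. Take the corresponding layering from the list. Send its heights to $T$ by
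$$(h,p)\mapsto(hs',\,q+\varepsilon p),$$
where $\varepsilon>0$ is small and rational. Do this for one block in each orbit, and extend equivariantly.

Only finitely many $h\in H$ are involved in $Q$ and at the chosen sites, and each $\rho'(h)\bar s$ is near $\rho(h)t=t$. So the result refines $L$, and its blocks have property $\mathcal P$.

If $\bar s>t$, then $\rho(h)\bar s>t$ for every $h\in H$. For the finitely many relevant $h$, this persists when $\rho'$ is near $\rho$ and $\varepsilon$ is small. Lowering is symmetric. ∎

In this construction, a block with trivial stabiliser may instead be given any layering with heights close to its own. In particular, it may be left unchanged if its height lies in $T$.

## 5. Infinite cyclic covers

**Lemma 5.1.** *Let $F_1,F_2$ be transverse, co-oriented, sphere-free surfaces in a region, with compact intersection. They can be changed by finitely many surgeries and cleanings, raising neither energy, so that their oriented double-curve sum has no negative sphere. If $F_2=\sigma F_1$ for a deck involution $\sigma$ of a connected region with boundary, this relation can be preserved.*

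*Proof.* Among the discs in either surface that are bounded by intersection curves, choose an innermost one $D$ of least weight. If $w(D)<\kappa$, surger the other surface along $D$ and clean. By (S1)–(S3) and the choice of $D$, its energy does not rise. The number of curves falls. When the process stops, every disc patch has weight at least $\kappa$.

In the equivariant case, operate with $D$ and $\sigma D$ together. They are disjoint. Otherwise they would form an invariant sphere, and $\sigma$ would have a fixed point in the ball it bounds. ∎

**Proposition 5.2.** *Let $\hat\Omega\to\Omega$ have infinite cyclic deck group $\langle\tau\rangle$.*

(a) *If $\hat\Omega$ is connected and $\Omega$ has property $\mathcal P$, there is a $\mathcal P$-layering with heights in $\mathbb Z$, on which $\tau$ acts by $+1$.*

(b) *If there is a $\mathcal P$-layering with heights in $\mathbb R$, on which $\tau$ acts by $+1$, then $\Omega$ has property $\mathcal P$.*

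*Proof.* Let $\tau$ translate to the right. An *interface* is a cut of $\hat\Omega$ that is parallel to the top far to the left, and parallel to the bottom far to the right. Differences of $w$, $\chi$ and $E$ between interfaces are well defined.

**(a), Step 1.** *Suppose $\partial_+\Omega$ minimises $E_\lambda$ among sphere-free cuts, for some $\lambda>0$. Then no compact change of $\partial_+\hat\Omega$ without spheres of weight less than $2\lambda$ lowers $E_\lambda$.*

Suppose such a change exists, and repeat it with period $N$, a large power of 2. Any additional spheres have large weight. After cleaning, we get a sphere-free cut of $\hat\Omega/\tau^N$ with energy less than $NE_\lambda(\partial_+\Omega)$.

Apply Lemma 5.1, with $\lambda$ in place of $\kappa$, to this cut and its image under $\tau^{N/2}$. The two sums descend to $\hat\Omega/\tau^{N/2}$. One of them, after cleaning, has energy less than $(N/2)E_\lambda(\partial_+\Omega)$. Continuing down to $\Omega$ gives a contradiction.

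**Step 2.** Energy is bounded below on sphere-free interfaces. To see this, splice in a fixed transition from bottom back to top, far to the right. Then use Step 1 and the equality $E(\partial_+\Omega)=E(\partial_-\Omega)$. Since $\kappa$ is rational, some sphere-free interface $\Sigma$ has least energy. So do all its translates.

Let the ends of $\Sigma$ spiral towards $\partial_\pm\hat\Omega$, so that the ends of all translates are disjoint and nested. For a large power $N$ of 2, $\tau^N\Sigma$ lies above $\Sigma$.

We can halve $N$ as follows. Put $\theta=\tau^{N/2}$, and apply Lemma 5.1 to the projection of $\Sigma$ in $\hat\Omega/\theta^2$ and its image under $\theta$. Let $X$ be the upper side of the resulting interface, and put
$$g=\sum_{k\ge0}1_{\theta^kX}-\sum_{k<0}\bigl(1-1_{\theta^kX}\bigr).$$
Then $g\circ\theta=g+1$. The frontier of $\{g\ge1\}$, with corners rounded, is an interface lying below its $\theta$-translate. It uses each $\theta$-orbit of patches once, so it has the same energy. It has no negative sphere. Clean its projection in $\hat\Omega/\theta$.

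Thus we may assume that $\tau\Sigma$ lies above $\Sigma$. Normalise the projection of $\Sigma$ in $\Omega$, and let $W$ be the region between $\Sigma$ and $\tau^{-1}\Sigma$.

As in Lemma 2.3(b), a minimiser of a large compact part of $W$ extends to an interface without negative spheres. So such parts are taut. By Lemma 2.3, the translates of $W$ form a taut layering.

**Step 3.** Suppose $\Omega$ is stable but some block of $W$ is not. Then $W$ contains a least-energy interface with larger $\chi$ than $\Sigma$. Replace $\Sigma$ by it. Its translates are again nested. We show that this can happen only finitely often.

All interfaces obtained in this way lie below the original one. By Lemma 2.2, they are therefore parallel to the bottom to the right of a fixed compact set. So we can splice in the return to the top at a fixed place.

Stability implies that $\partial_+\Omega$ minimises $E_\lambda$ for some $\lambda>\kappa$. By Step 1, $E_\lambda$ is bounded below on our interfaces. Since $E_\kappa$ is constant on them, $\chi$ is bounded above.

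**(b).** Let $\Sigma$ be a level surface. It is an interface. Only finitely many heights of non-product layers lie between two translates of $\Sigma$. By Lemmas 2.3 and 4.1 and Proposition 3.2, large compact parts of the region between two translates have property $\mathcal P$. Every interface can be placed between two translates. So $\Sigma$ has least energy among sphere-free interfaces, and $E(\partial_+\Omega)=E(\partial_-\Omega)$.

Let $\Sigma_0$ be a minimiser of $\Omega$. Apply Lemma 5.1 to $\Sigma$ and the preimage of $\Sigma_0$, and call the resulting upper sides $X$ and $Y$.

For large $n$, define an interface $Z_n$ whose upper side is $\tau^{-n}(X\cap Y)$ on the left and $X\cup Y$ on the right. In the middle, both are bounded by the preimage of $\Sigma_0$. Then $Z_n$ has boundedly many spheres, none of them negative. Additivity under sums gives
$$E(Z_n)-E(\Sigma)\le n\bigl(E(\Sigma_0)-E(\partial_+\Omega)\bigr),$$
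$$\chi(Z_n)-\chi(\Sigma)=n\bigl(\chi(\Sigma_0)-\chi(\partial_+\Omega)\bigr)+O(1).$$

The first formula shows that $\Omega$ is taut, and that $Z_n$ has least energy after cleaning. All the $Z_n$ lie below one fixed translate of $\Sigma$. In the stable case this bounds $\chi(Z_n)-\chi(\Sigma)$ above. The second formula then gives $\chi(\Sigma_0)\le\chi(\partial_+\Omega)$. ∎

## 6. Free groups

**Proposition 6.1.** *Let $\Omega$ be a compact connected region with nonempty boundary, all of whose chambers have depth at most $3r$. Let $\pi_1\Omega\to F\to\Gamma$ be surjections, with $F$ free and $\Gamma$ left-orderable or trivial. The following are equivalent.*

1. *The $\Gamma$-cover has a free $\mathcal P$-layering.*
2. *$\Omega$ has property $\mathcal P$.*
3. *The $\Gamma$-cover is $\mathcal P$-flexible.*

*Proof.* Clearly 3 implies 1. For trivial $\Gamma$, the remaining implications follow from Lemma 2.3 and Proposition 3.2. So assume that $\Gamma$ is nontrivial.

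**The induction.** Let $\hat\Omega$ be the $F$-cover. Call two sites *close* if they are joined by a chain of at most $6r$ chambers. We use induction on the number $\mu$ of $F$-orbits of ordered close pairs. The graph of close pairs is connected.

Consider a shallow layering of $\hat\Omega$ in which the sites do not all have the same height. Let $V$ be a block with stabiliser $H$. Then $H$ is free, and $\pi_1(V/H)$ maps onto $H$. The $H$-orbits of close pairs in $V$ inject into the $F$-orbits of close pairs in $\hat\Omega$. The image omits every pair with unequal heights. So $V/H$ has smaller $\mu$, and the proposition holds for it.

**A path of actions.** Let $\rho_1$ be an action of $F$ on $I$ that factors through $\Gamma$ and does not fix $0$. Choose a basis $a_1,\dots,a_k$ of $F$ with $\rho_1(a_1)(0)>0$. Let $\rho_0(a_1)$ move every interior point up, and let $\rho_0(a_i)$ be the identity for $i>1$. Define
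$$\rho_u(a_i)=u\rho_1(a_i)+(1-u)\rho_0(a_i),\qquad 0\le u\le1.$$
These are actions by homeomorphisms. Choose an open interval $J\ni0$ such that every $\rho_u(a_1)$ moves every point of $\bar J$ up.

Fix a site $x$ of $\hat\Omega$. Let $A$ be the set of $u$ for which $\rho_u$ has a real $\mathcal P$-layering in which $x$ has height in $J$.

**Claim.** *$A$ is either empty or all of $[0,1]$.*

Whenever $x$ has height in $\bar J$, the sites $x$ and $a_1x$ have different heights. So the inductive hypothesis applies to every block.

Let $u_n\in A$ tend to $u$. By induction and Lemma 4.4, there are free $\mathcal P$-layerings in scales over $\rho_{u_n}$, with the real height of $x$ in $J$. Lemma 4.3 gives a limit for $\rho_u$, with the height of $x$ in $\bar J$. Its blocks carry free $\mathcal P$-layerings, so by induction they are flexible.

For every $u'$ near $u$, Lemma 4.4 now gives a free $\mathcal P$-layering over $\rho_{u'}$. By raising or lowering $x$ if necessary, we keep its real height in $J$. Merge the layers of equal real height, that is, apply Lemma 4.3 to a constant sequence. By induction the result is a real $\mathcal P$-layering. So the closure of $A$ lies in its interior, which proves the claim.

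**1 implies 2.** Let $T'$ be the countable set of heights of the non-product layers in the given layering. Let $\rho_1$ be the action on the completion of $T'\times\mathbb Q$, parametrised so that $x$ has height $0$. Pulling the layering back to $\hat\Omega$ shows that $1\in A$. Hence $0\in A$.

The layering for $\rho_0$ descends to an infinite cyclic cover. The heights $1$, $(-1,1)$ and $-1$ divide $\Omega$ into three stacked regions. The outer two have property $\mathcal P$ by Lemma 2.3. The middle one has it by Proposition 5.2(b). Now apply Proposition 3.2.

**2 implies 3.** Given an order on $\Gamma$, let $\rho_1$ be the action on the completion of $\Gamma\times\mathbb Q$, parametrised so that $0\in\Gamma\times\mathbb Q$. Proposition 5.2(a) shows that $0\in A$. Hence $1\in A$.

The layering for $\rho_1$ descends to the $\Gamma$-cover, where its blocks are flexible by induction. Apply Lemma 4.4 with the scale $\Gamma\times\mathbb Q$. ∎

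## 7. Increasing κ

We now assume the hypothesis of Theorem A.

**Lemma 7.1.** *Let $B\subset M$ be a compact connected 3-dimensional submanifold such that the image of $\pi_1B$ fixes a point of $\mathbb R$. Then $\pi_1B\to G$ factors through a free group.*

*Proof.* Use induction on the sum of the squares of the genera of the components of $\partial B$. If all components are spheres, the image is trivial or all of $G$, and the latter is excluded.

Otherwise, since no component of $\partial B$ is an incompressible surface, $\partial B$ has a compressing disc. If the disc lies outside $B$, attach a 2-handle along it. This does not change the image in $G$. If it lies inside $B$, cut along it. This expresses $\pi_1B$ as $\pi_1B_1*\mathbb Z$ or $\pi_1B_1*\pi_1B_2$. The inductive hypothesis applies in each case. ∎

The group $G$ is left-orderable by [BRW]. Order it first by the value $g(0)\in\mathbb R$, and break ties with a fixed left order. Put $T=G\times\mathbb Q$, and let $I$ be its completion.

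The map $(g,q)\mapsto g(0)$ induces, by taking suprema, an equivariant map from the interior of $I$ to $\mathbb R$. So the stabiliser of each interior point of $I$ fixes a point of $\mathbb R$.

Fix a lift $\gamma\subset\tilde M$ of a homotopically nontrivial edge. The *pin height* of a layering is the greatest $t$ for which $W_t$ meets $\gamma$. The blocks of that $W_t$ which meet $\gamma$ are *pinned*. Blocks that are not translates of pinned blocks are *unpinned*.

The top of a pinned block misses $\gamma$. If the pin height lies in $T$, then the two ends of $\gamma$ cannot both have that height. So in a pinned block every component of $\gamma$ meets the bottom, and stability relative to $\gamma$ is defined.

**Lemma 7.2.** *Let $L$ be a limit of taut layerings $L_n$ with heights in $T$ and a common pin height $t_0$. Then all blocks of $L$ have interior heights and are taut-flexible. A block of $L$ is stable-flexible if, for large $n$, all blocks of $L_n$ inside it are stable.*

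*Proof.* The bottom of the level $W_1$ of $L$ is $G$-invariant. So it covers a closed, sphere-free normal surface in $M$. By the count in Lemma 4.2, the energy of this surface is the sum of $E(\partial_-V)-E(\partial_+V)$ over the orbits of blocks of $L_n$ inside $W_1$. Each term is zero, so the surface is empty.

Since $L$ has pin height $t_0$, the level $W_1$ is not all of $\tilde M$. Hence it is empty. The same applies to $W_{-1}$.

Let $V$ be a block of $L$ with stabiliser $H$. Then $H$ fixes a point of $\mathbb R$. Each tetrahedron meets finitely many translates of $V$, and the corresponding layers can be realised disjointly. So $V/H$, shrunk slightly away from its vertical boundary, embeds in $M$. Apply Lemma 7.1, and then apply Proposition 6.1 to the layering that $L_n$ induces on $V$. ∎

**Proposition 7.3.** *If $\tilde M$ has a taut layering with heights in $T$, then it has a stable one.*

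*Proof.* Let $t_0\in T$ be the pin height of the given layering. Choose one lift of each site of $M$. Let $\Phi$ be the sum of the real heights of these lifts. It is bounded, and it is continuous under the limits of Lemma 4.3.

**Step 1: maximise $\Phi$.** Consider all taut layerings with heights in $T$ and pin height $t_0$. Let $L$ be the limit of a sequence along which $\Phi$ tends to its supremum. The pinned blocks of $L$ have trivial stabilisers and are taut.

If $L$ had an unpinned block, Lemmas 7.2 and 4.4 would let us raise all unpinned blocks and leave the pinned ones unchanged. This would exceed the supremum. So $L$ has no unpinned blocks, and its heights lie in $Gt_0\subset T$.

Let $\Sigma$ be a normal minimiser of a pinned block that misses $\gamma$. Both sides of $\Sigma$ are taut. If the upper side contained a site, we could raise that side without changing the pin height, and again exceed the supremum. So the upper side is a product, and $\Sigma$ is parallel to the top. In particular, the pinned blocks are stable relative to $\gamma$.

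Let $\mathcal S$ be the set of taut layerings with heights in $T$ and pin height $t_0$ such that:

- the unpinned blocks are stable;
- the pinned blocks are stable relative to $\gamma$.

We have shown that $\mathcal S$ is nonempty.

**Step 2: minimise $\Phi$ on $\mathcal S$.** Let $L$ now be the limit of a minimising sequence $L_n\in\mathcal S$. For large $n$, the pinned blocks of $L_n$ lie in pinned blocks of $L$. So by Lemma 7.2, the unpinned blocks of $L$ are stable-flexible.

On each pinned block $C$ of $L$, the layering $L_n$ induces a finite stack of layers. Let $C'$ be the union of those of height at least $t_0$, and let $C''$ be the rest. By Lemma 2.3 and Proposition 3.2, $C'$ is stable relative to $\gamma$ and $C''$ is stable.

Give each $C'$ height $t_0$, give each $C''$ a slightly lower height, and lower the unpinned blocks by Lemma 4.4. The result lies in $\mathcal S$. Since $\Phi$ cannot fall below its infimum, there are no unpinned blocks, and each $C''$ has no sites and is a product. Thus $L$ itself lies in $\mathcal S$ and minimises $\Phi$.

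**Step 3: $L$ is stable.** Suppose a pinned block $C$ is not stable. Let $\Sigma$ be a normal minimiser of $C$ with maximal $\chi$. Then $\chi(\Sigma)>\chi(\partial_+C)$, so $\Sigma$ meets $\gamma$.

The lower side of $\Sigma$ is stable. The upper side meets $\gamma$ and is stable relative to it. If the lower side contained a site, we could lower that side and stay in $\mathcal S$. So it is a product, and
$$\chi(\partial_-C)>\chi(\partial_+C).$$

Any stable block could also be lowered, because $C$ keeps the pin height at $t_0$. So no block is stable, and every block satisfies the displayed inequality. This contradicts Lemma 4.2. ∎

**Proposition 7.4.** *For $\kappa=K$, there is a taut layering of $\tilde M$ with heights in $T$.*

*Proof.* We first treat small $\kappa$. Fix a vertex $v$ of $\tilde M$, and give $gv$ height $(g,0)$. In each tetrahedron, use the normal discs that separate higher vertices from lower ones (compare [BHW, Du]).

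Every non-product chamber contains a vertex. So this layering is shallow, and has a single orbit of blocks. Let $B$ be the block containing $v$.

Each homotopically nontrivial edge of $M$ gives one edge leading up from $v$ and one leading down. Hence the sides of level surfaces have no compact components, and $B$ is a region. It also follows that $w(\partial_+B)=w(\partial_-B)$. Every segment of $\beta\cap B$ not at $v$ joins top to bottom. So the normal cuts of least weight are exactly $\partial_\pm B$, according to which side contains $v$.

These two cuts have equal $\chi$ by Lemma 4.2. Since $\chi$ is bounded above on sphere-free cuts, $B$ is taut for some small rational $\kappa_0>0$.

Only finitely many collections of blocks occur in free shallow layerings of $\tilde M$. For each block, only finitely many pairs $(w,\chi)$ can compete with its boundary when $\kappa\in[\kappa_0,K]$. So tautness of that block is defined by finitely many weak rational linear inequalities in $\kappa$. Hence there is a greatest $\kappa^*\le K$ at which a taut layering with heights in $T$ exists, and $\kappa^*$ is rational.

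By Proposition 7.3, there is a stable layering at $\kappa^*$. Each of its blocks has $\chi(\partial_-)\le\chi(\partial_+)$, and Lemma 4.2 forces equality. Thus both boundary cuts maximise $\chi$ among minimisers. They therefore remain minimisers for slightly larger $\kappa$. So $\kappa^*=K$. ∎

## 8. The foliation

For each integer $K$, let $L_K$ be the layering given by Proposition 7.4.

**Lemma 8.1.** *Lemma 2.1 holds, with $\kappa=K$, for each level surface of $L_K$ and all discs in $\tilde M$.*

*Proof.* For a curve $c$ on a level surface, let $a(c)$ be the weight of the disc it bounds there, or $\infty$ if it bounds none. Let $P\subset W_t$ be a properly embedded compact planar surface with boundary $c_0,\dots,c_k$. Then
$$a(c_0)\le w(P)+\sum_{j\ge1}a(c_j)\quad\text{whenever the right side is less than }K.\tag{3}$$
To see this, cap off $c_1,\dots,c_k$ in an external collar of $W_t$. Then apply Lemma 2.1 in a large compact part of $W_t$, which is taut by Lemma 2.3.

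Next, suppose $c$ is carried to another level through layers that are products in every tetrahedron that $c$ meets. Then $\min(a(c),K)$ does not change. Indeed, all level discs of weight less than $K$ bounded by $c$ lie in a fixed finite set of tetrahedra. These contain finitely many non-product layers. Across each such layer, apply (3) to a vertical annulus, in both directions.

Now let $D$ be a disc as in Lemma 2.1. In the finitely many tetrahedra meeting $D$, delete the levels that are products in all of them. The remaining level surfaces cut $D$ into planar pieces. Apply (3) and the preceding paragraph, working outwards from the innermost pieces. ∎

**Lemma 8.2.** *The number of orbits of non-product chambers of $L_K$ is bounded independently of $K$.*

*Proof.* A tetrahedron has eight sites, so it contains at most eight chambers that are not prisms. Every non-product prism lies in a slab of the top or bottom of a block, and slabs end only on chambers that are not prisms. So the number of orbits of slabs, and the lengths of their boundary curves, are uniformly bounded.

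By Lemma 2.2, each slab has at most $d\,w(D)$ prisms, where $D$ is a disc in a level surface bounded by one of these curves. Suppose there were such discs $D_K$ of unbounded weight.

Up to $G$ and normal isotopy, there are finitely many possible neighbourhoods of $\partial D_K$ in a level surface. Pass to a subsequence on which they all agree, and fix one of its discs $D_{K_0}$. For $K>w(D_{K_0})$, Lemma 8.1 applied to a pushed-off copy of $D_{K_0}$ gives $w(D_K)\le w(D_{K_0})$. This is a contradiction. ∎

*Proof of Theorem A.*

**The limit layering.** By Lemma 8.2, pass to a subsequence on which the pattern of cuts is constant. Pass to a further subsequence on which each comparison between the heights of two non-product layers is eventually constant. The limiting comparisons define a layering with heights in a countable ordered set $T_\infty$. The group $G$ acts freely on $T_\infty$.

Every compact portion of a level surface of this layering occurs in $L_K$ for all large $K$ in the subsequence. By Lemma 4.1, the level surfaces have no compact components. They also satisfy the conclusion of Lemma 8.1 for discs of every weight, because a level disc of bounded weight has bounded diameter. By the loop theorem, all their components are planes.

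Each component of a level $W_t$ is irreducible, is bounded by planes, and is a product outside a compact set. Removing its product ends leaves a compact manifold bounded by spheres. Each sphere consists of a top disc, a vertical annulus and a bottom disc. By irreducibility, the compact manifold is a ball. So the component is $\mathbb R^2\times[0,1]$. Applying the conclusion of Lemma 8.1 in both directions shows that its top and bottom discs have equal weight.

**The foliation.** Identify the Dedekind completion of $T_\infty\times\mathbb Q$ with $\mathbb R$. Each $t\in T_\infty$ gives an open interval $I_t$. Each point of the closed set $Z=\mathbb R\setminus\bigcup_t I_t$ determines a normal surface, which separates the higher layers from the lower ones.

On each edge of $\tilde M$, choose equivariantly a continuous piecewise monotone function to $\mathbb R$ that realises the layering of that edge. Take its values at vertices and turning points in the appropriate intervals $I_t$. For each $z\in Z$, join the points of value $z$ by the prescribed straight normal arcs.

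In each tetrahedron, the resulting curves form finitely many closed parallel families. Span each family by a continuous family of disjoint normal discs. This gives a $G$-invariant co-oriented lamination whose complementary regions are the components of the $W_t$.

These regions are products with trivial stabiliser. Fill them equivariantly with planes indexed by $I_t$. We obtain a co-oriented foliation $\mathcal F$ of $M$. The height function on $\tilde M$ gives it a transverse $(G,\mathbb R)$-structure.

**Tautness.** Suppose $\mathcal F$ has a compact leaf $F$. The added leaves are planes, so $F$ belongs to the lamination. It is therefore normal, and $w(F)>0$. It separates $M$, because $b_1(M)=0$.

Orient the monotone arcs of $\beta$ upwards. At the vertex and at each turning point, define the *excess* as the number of incoming arcs minus the number of outgoing arcs. In each complementary region of the lamination the total excess is zero, because its top and bottom discs have equal weight.

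The side of $F$ into which the co-orientation points contains each complementary region either wholly or not at all. So its total excess is zero. But every arc crossing $F$ enters that side, so its total excess is $w(F)>0$. This is a contradiction.

Thus $\mathcal F$ has no compact leaf. Every noncompact leaf meets a closed transversal, so $\mathcal F$ is taut. ∎

## References

[BC] S. Boyer, A. Clay, *Foliations, orders, representations, L-spaces and graph manifolds*, Adv. Math. 310 (2017).

[BGW] S. Boyer, C. Gordon, L. Watson, *On L-spaces and left-orderable fundamental groups*, Math. Ann. 356 (2013).

[BHW] H. Baik, S. Hensel, C. Wu, *Foliations from left orders*, arXiv:2108.09694.

[Bo] J. Bowden, *Approximating $C^0$-foliations by contact structures*, Geom. Funct. Anal. 26 (2016).

[BRW] S. Boyer, D. Rolfsen, B. Wiest, *Orderable 3-manifold groups*, Ann. Inst. Fourier 55 (2005).

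[Ca1] D. Calegari, *Leafwise smoothing laminations*, Algebr. Geom. Topol. 1 (2001).

[Ca2] D. Calegari, *Problems in foliations and laminations of 3-manifolds*, Proc. Sympos. Pure Math. 71 (2003).

[Du] N. Dunfield, *Floer homology, group orderability, and taut foliations of hyperbolic 3-manifolds*, Geom. Topol. 24 (2020).

[Ga] D. Gabai, *Foliations and the topology of 3-manifolds*, J. Differential Geom. 18 (1983).

[GO] D. Gabai, U. Oertel, *Essential laminations in 3-manifolds*, Ann. of Math. 130 (1989).

[HRRW] J. Hanselman, J. Rasmussen, S. Rasmussen, L. Watson, *L-spaces, taut foliations, and graph manifolds*, Compos. Math. 156 (2020).

[JR] W. Jaco, J. H. Rubinstein, *0-efficient triangulations of 3-manifolds*, J. Differential Geom. 65 (2003).

[Ju] A. Juhász, *A survey of Heegaard Floer homology*, in New Ideas in Low Dimensional Topology, World Scientific (2015).

[KR] W. Kazez, R. Roberts, *$C^0$ approximations of foliations*, Geom. Topol. 21 (2017).

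[Li] T. Li, *Taut foliations of 3-manifolds with Heegaard genus two*, arXiv:2202.00737.

[MSY] W. Meeks, L. Simon, S.-T. Yau, *Embedded minimal surfaces, exotic spheres, and manifolds with positive Ricci curvature*, Ann. of Math. 116 (1982).

[OS] P. Ozsváth, Z. Szabó, *Holomorphic disks and genus bounds*, Geom. Topol. 8 (2004).

[Sc] M. Scharlemann, *Sutured manifolds and generalized Thurston norms*, J. Differential Geom. 29 (1989).

[Za] S. Zannad, *A sufficient condition for a branched surface to fully carry a lamination*, arXiv preprint (2005).

[Zh] B. Zhao, *Left orderability, foliations, and transverse $(\pi_1,\mathbb R)$ structures for 3-manifolds with sphere boundary*, arXiv:2107.09272.
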